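\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\res}{\operatorname{res}}
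\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\vect}[1]{\langle #1\rangle}

\title[Limits of the power maps]{Existentially closed limits of the power maps on the complex field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic first-order theory of the complex field with the map $x\mapsto x^n$. The truth value of any sentence is a periodic function of $n$, with $O(N^\varepsilon)$ exceptions below $N$ for every $\varepsilon>0$. The limit structures are superstable, and they are existentially closed relative to a predimension. The Zilber--Pink conjecture for tori would make the set of exceptions finite.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Existentially closed structures are usually obtained by an abstract chain construction. They say much more when they also arise as limits of concrete structures, since every theorem on the limit is then a uniform theorem on its approximations. The standard example is Hrushovski's theorem \cite{Hru04} that algebraically closed fields with the Frobenius maps $x\mapsto x^q$ converge, as $q$ grows, to the existentially closed difference fields.

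In \cite{dE21}, d'Elb\'ee constructed the theory ACF$_p$G of algebraically closed fields of characteristic $p$ with a generic additive subgroup. In characteristic $0$ the corresponding class is not elementary. D'Elb\'ee, Kaplan and Neuhauser \cite{dEKN} showed that it is nevertheless NSOP$_1$ in Robinson's logic, and that an ultraproduct of models of ACF$_p$G is existentially closed as a field with a subspace over a pseudo-finite field. There is also a generic theory of fields with an endomorphism of the multiplicative group, which is NSOP$_1$ and not simple \cite{dE22}. The subgroups in these results are generic by construction, even in the factors of the ultraproduct.

This leads one to ask what happens to explicit subgroups in characteristic $0$. The first case is the subgroup $y=x^n$ of $(\CC^\times)^2$, that is, the structure
$$M_n=(\CC,+,\cdot,x\mapsto x^n),$$
the counterpart of the Frobenius in characteristic $0$. Each $M_n$ is definable in the field $\CC$, but not uniformly in $n$. A sentence may say that $2^n+3^n=5^n$, or that two polynomials in $x$, $x^n$ and $(1-x)^n$ have a common root, and it may quantify over the coefficients of such equations any number of times.

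We prove that every sentence, with parameters from $\CC$, holds in $M_n$ exactly for the $n$ in a finite union of arithmetic progressions, up to a set with $O(N^\varepsilon)$ elements below $N$ for every $\varepsilon>0$ (Theorem \ref{limit law}). Along all ultrafilters that avoid sufficiently sparse sets, the ultraproduct of the $M_n$ is existentially closed relative to a predimension (Theorem \ref{ec}), its theory depends only on the limit of $n$ in $\widehat\Z$ (Theorem \ref{elementary}), and it is superstable (Theorem \ref{superstable}). So the power maps converge to a structure of the kind introduced by Hrushovski in \cite{Hru93}. These results are unconditional.

Limit theories of this kind are known for curves and for polynomials with algebraically independent coefficients \cite{CHKP,Koi05}. The closest earlier work is Zilber's theory of raising to powers \cite{Zil02,Zil03}, whose predimension we use. For a generic exponent, the predimension inequality is a theorem of Bays, Kirby and Wilkie \cite{BKW}, and the existence of solutions was proved in general by Gallinaro \cite{Gal23}. Both steps meet an obstacle when the exponent is a large integer. The inequality becomes a case of the Zilber--Pink conjecture, as Zilber observed, and this case includes the question of Levin studied in \cite{BH15}. As for existence, the subgroups involved are closed rather than dense, so all the solutions of a system could escape to the boundary. Dill and Gallinaro \cite{DG25} exclude this for geometrically non-degenerate varieties, but we need degenerate ones as well, such as products of curves.

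We will first prove the predimension inequality for almost all $n$ (Theorem \ref{schanuel}). For this we combine the method of \cite{BKW} with the Pila--Wilkie theorem, used to count the bad exponents themselves. We will then prove the existence of solutions (Theorem \ref{existence}), which is the main step. The equations are specialized one at a time, in a carefully chosen order, and each time only a negligible fraction of the solutions is lost. The order comes from a formula for the degree of a monomial map, which is proved in the appendix. The classification follows by back and forth.

We do not prove that the exceptional sets are finite. We show that this is equivalent to the case of the Zilber--Pink conjecture mentioned above.

\section{Preliminaries}

This section introduces the structures we work with, and collects what we need about differential forms. Fix a countable algebraically closed subfield $k\subseteq\CC$, and let $\mu$ be the group of roots of unity.

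\subsection{Fields with a multiplicative endomorphism}

\begin{definition}
Let $L_\theta$ be the language of rings with constants for $k$ and a unary function symbol $\theta$. A \emph{$\theta$-field} is an algebraically closed field $F\supseteq k$ in which $\theta(0)=0$ and $\theta$ is an endomorphism of $F^\times$. A \emph{subspace} of $F$ is a divisible subgroup of $F^\times$ containing $\mu$.
\end{definition}

We let $t$ act as $\theta$, so that $F^\times$ is a $\Z[t]$-module and $F^\times/\mu$ is a $\Q[t]$-module. Subspaces correspond to $\Q$-subspaces of $F^\times/\mu$. The submodule generated by a subspace $B$ is again a subspace, denoted $\vect B$.

\begin{notation}
For $x\in(F^\times)^m$ and $a=\sum_i t^iq_i\in\Z[t]^m$, put $x^a=\prod_i\theta^i(x^{q_i})$. Once a coherent system of roots $x^{1/r}$ is chosen, this makes sense for $a\in\Q[t]^m$. For a $\Q$-subspace $Y\subseteq\Q^m$, put $x^Y=\{x^q: q\in Y\cap\Z^m\}$. If $U$ is a subspace of $E^m$, for a field $E\supseteq\Q$, then $U\cap Y$ means $U\cap(Y\otimes E)$.
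\end{notation}

\begin{definition}
Let $B$ be a subspace, and let $X\subseteq F^\times$ be a set such that the subspace $XB$ they generate has finite dimension over $B$. Define
$$\delta(X/B)=\td(X/k(B))+\rk_{\Q[t]}\bigl(\vect{XB}/\vect B\bigr)-\dim_\Q(XB/B).$$
Call $B$ \emph{strong} if $\delta(X/B)\ge0$ for all such $X$. A subfield $A\supseteq k$ is \emph{closed} if it is algebraically closed, $\theta(A)\subseteq A$, and $A^\times$ is strong. We then write $\delta(X/A)$ for $\delta(X/A^\times)$. Say that $F$ has the \emph{Schanuel property} if $\mu$ is strong.
\end{definition}

Explicitly, the Schanuel property says that if $x$ is multiplicatively independent and $x^{a_1}=\dots=x^{a_e}=1$, with $a_1,\dots,a_e\in\Z[t]^m$ independent over $\Q(t)$, then $\td(x/k)\ge e$.

Let $A$ be closed and let $x$ be multiplicatively independent over $A^\times$. The \emph{module of relations} of $x$ over $A$ is $N=\{a\in\Q[t]^m:x^a\in A^\times\}$. If $L$ is its $\Q(t)$-span, then for every $Y\subseteq\Q^m$,
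\begin{equation}\label{delta}
\delta(x^Y/A)=\td(x^Y/A)-\dim(L\cap Y).
\end{equation}

\begin{remark}\label{basic}
The function $\delta$ is additive in towers, and $\delta(X/B)\le\delta(X/X\cap B)$ for subspaces $X,B$. As usual, it follows that being strong is transitive. It is also preserved by unions of chains. If $B$ is strong, then:
\begin{enumerate}
\item every element of $F^\times$ lies in a strong subspace of finite dimension over $B$, obtained by minimizing $\delta$;
\item if $\delta(X/B)=0$, then $XB$ is strong, and $\delta(X/B')=0$ for every strong $B'\supseteq B$.
\end{enumerate}
\end{remark}

An \emph{isomorphism of subspaces} $B\to B'$ is a group isomorphism that extends both to a $k$-isomorphism $k(B)\to k(B')$ and to an isomorphism of $\Z[t]$-modules $\vect B\to\vect{B'}$.

\begin{lemma}\label{closure}
If $B$ is strong, then the smallest algebraically closed $\theta$-invariant subfield $\widehat B$ containing $k$ and $B$ is closed. Every isomorphism $B\to B'$ between strong subspaces of two $\theta$-fields extends to an $L_\theta$-isomorphism $\widehat B\to\widehat{B'}$.
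\end{lemma}

\begin{proof}
We reach $\widehat B$ by a chain of steps, each adjoining to the current subspace $B$ an element $x\notin B$ and its roots, where either $x$ is algebraic over $k(B)$ or $x\in\vect B$. In both cases $\delta(x/B)\le0$. Hence $\delta(x/B)=0$, and the new subspace is strong.

In the first case, let $x'$ and its roots be the images under an extension of the field isomorphism. As $\delta=0$ on both sides, $x$ and $x'$ generate free $\Q[t]$-modules over $\vect B$ and $\vect{B'}$, so the module isomorphism extends. In the second case, take the images under the module isomorphism. As $\delta=0$ on both sides, $x$ and $x'$ are transcendental over $k(B)$ and $k(B')$, so the field isomorphism extends.
\end{proof}

In particular, if $F$ has the Schanuel property, then any $S\subseteq F$ is contained in a closed subfield of size $\abs S+\aleph_0$.

\subsection{Power fields}

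\begin{definition}
Let $M_n$ be the $\theta$-field $\CC$ with $\theta(x)=x^n$. A \emph{power field} is an ultraproduct $M=\prod_{i\in I}M_{n_i}/\cU$ such that the class $\nu$ of $(n_i)$ in $\N^\cU$ is infinite.
\end{definition}

An ultraproduct of sets or of maps is called \emph{internal}. Since $\nu$ is infinite, $\cU$ is countably incomplete. So a countable family of internal sets with the finite intersection property has a common point, and $M$ is $\aleph_1$-saturated.

We also view $\nu$ as an element of $M$. It is transcendental over $\Q$, so substituting $\nu$ for $t$ preserves the dimensions $\dim(L\cap Y)$. Every internal derivation $\partial$ satisfies $\partial\nu=0$ and
\begin{equation}\label{log derivative}
\frac{\partial (x^a)}{x^a}=a(\nu)\cdot\Bigl(\frac{\partial x_1}{x_1},\dots,\frac{\partial x_m}{x_m}\Bigr)\qquad(a\in\Z[t]^m).
\end{equation}

\begin{remark}\label{generic}
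Let $A\subseteq M$ be countable, and fix representatives of its elements. Their $i$-th coordinates generate a countable subfield $A_i\subseteq\CC$. Choosing complex numbers algebraically independent over $A_i$ for each $i$, we get $\beta_1,\dots,\beta_d\in M$, which we call \emph{internally generic} over $A$. There are internal derivations $\partial_1,\dots,\partial_d$ that vanish on $A$, with $\partial_l\beta_l=\beta_l$ and $\partial_l\beta_j=0$ for $j\ne l$.
\end{remark}

\begin{remark}\label{S elementary}
A failure of the Schanuel property is the realization of a partial type over $k$. By saturation, if a power field has the Schanuel property, then so does every model of its theory.
\end{remark}

\subsection{Logarithmic forms}

Let $C\subseteq K$ be fields of characteristic $0$ and let $x\in(K^\times)^m$. For $q\in C^m$, write
$$\eta(q)=\sum_i q_i\,\frac{dx_i}{x_i}\in\Omega_{K/C},$$
and for a $\Q$-subspace $Y\subseteq\Q^m$ write $\rho(Y)=\td(x^Y/C)$. The \emph{rank} of a set of forms is the dimension of its $K$-span, so $\eta(Y)$ has rank $\rho(Y)$. For an irreducible variety $V\subseteq\Gm^m$, we use this notation with $x$ a generic point of $V$. The next lemma is the argument of Ax \cite{Ax71}, in the form that we need.

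\begin{lemma}\label{ax lemma}
Let $U\subseteq C^m$ be a $C$-subspace, and let $r$ be the rank of $\eta(U)$.
\begin{enumerate}
\item Suppose that $C$ is the field of constants of a set of derivations of $K$, each of which annihilates $\eta(U)$. Let $Y$ be spanned by the $q\in\Z^m$ with $x^q\in C$. Then $r=\dim U-\dim(U\cap Y)$.
\item In general, there is $Y\subseteq\Q^m$ with $\dim U-r\le\dim(U\cap Y)-\rho(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The forms in $\eta(U)$ are closed, so their Lie derivatives along the given derivations vanish. Differentiating a minimal $K$-linear relation among them, normalized to have a coefficient $1$, shows that its coefficients lie in $C$. So $r=\dim_C\eta(U)$, and it remains to see that $\ker\eta=Y\otimes C$. Suppose $\eta(\sum_l c_lq_l)=0$, with $q_l\in\Z^m$ and $c_l\in C$ independent over $\Q$. Taking residues shows that no $x^{q_l}$ has a zero or a pole on a normal projective model of $C(x)$. Hence $x^{q_l}$ is algebraic over $C$, and so it is a constant.

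(2) We may assume $K=C(x)$. Put $d=\td(K/C)$. The $C$-derivations annihilating $\eta(U)$ form a space of dimension $d-r$. Let $C'$ be its field of constants, and let $Y$ be given by (1) for $C'$. The same space is the annihilator of $\eta(U)$ among the $C'$-derivations, so
$$d-r=\td(K/C')-\dim U+\dim(U\cap Y).$$
Finally, $\td(K/C')\le d-\rho(Y)$.
\end{proof}

Let $K$ be a valued field with valuation ring $O$, maximal ideal $\fm$ and residue map $\res$. Denote by $K^{\mathrm{gr}}$ the fraction field of the associated graded ring, and by $\bar y\in K^{\mathrm{gr}}$ the leading term of $y\in K^\times$. The map $y\mapsto\bar y$ is multiplicative, with kernel $1+\fm$.

\begin{lemma}\label{reduction}
Suppose that $K$ is algebraically closed, and that the valuation is trivial on a subfield $A$ of characteristic $0$. If $\gamma_i\in O$ and $\sum_i\gamma_i\,dy_i/y_i=0$ in $\Omega_{K/A}$, then $\sum_i\res(\gamma_i)\,d\bar y_i/\bar y_i=0$ in $\Omega_{K^{\mathrm{gr}}/A}$.
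\end{lemma}

\begin{proof}
Let $\kappa$ be a lift of the residue field that contains $A$, and let $\Gamma$ be the value group. By Kaplansky's theorem \cite{Kap42}, $K$ embeds over $\kappa$ in the Hahn field $\kappa((T^\Gamma))$. This identifies $K^{\mathrm{gr}}$ with $\kappa(T^\Gamma)$. The $A$-derivations of $\kappa$, and the derivations $T^\gamma\mapsto\chi(\gamma)T^\gamma$ for additive $\chi:\Gamma\to\kappa$, act termwise on both fields. Each of them satisfies $\res(\partial y/y)=\partial\bar y/\bar y$, so it annihilates the second form. These derivations separate the elements of $\Omega_{K^{\mathrm{gr}}/A}$.
\end{proof}

\section{The Schanuel property}

In this section we show that almost every power field has the Schanuel property.

\begin{definition}
For $\varepsilon>0$, let $\mathcal I_\varepsilon$ be the ideal of sets $S\subseteq\N$ such that $\abs{S\cap[1,N]}=O(N^\varepsilon)$. A set is \emph{sparse} if it belongs to every $\mathcal I_\varepsilon$. An ultrafilter on $\N$ is \emph{wide} if it is disjoint from some $\mathcal I_\varepsilon$.
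\end{definition}

We use three known results. The structure $\R_{\mathrm{an},\exp}$ is o-minimal \cite{DM94}, and we take it with every real number named.

\begin{fact}[{\cite[Theorem 3]{Ax71}}]\label{ax}
Let $C$ be the field of constants of a set $\Delta$ of derivations of a field of characteristic $0$. Suppose $\partial z_i=\partial x_i/x_i$ for all $\partial\in\Delta$ and $i\le m$, and that $z_1,\dots,z_m$ are $\Q$-linearly independent modulo $C$. Then $\td(z,x/C)\ge m+\rk(\partial z_i)_{\partial,i}$.
\end{fact}

\begin{fact}[{\cite[Proposition 6.2]{PW06}}]\label{pw}
Let $(Z_b)$ be a family of subsets of $\R^s$ of dimension less than $s$, definable in an o-minimal expansion of the real field, and let $\varepsilon>0$. There are $g,c$ such that, for all $b$ and all $H\ge1$, the integer points of $Z_b\cap[-H,H]^s$ lie on at most $cH^\varepsilon$ algebraic hypersurfaces of degree at most $g$.
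\end{fact}

The cited statement concerns rational points in the unit cube. The version above follows by the maps $y_i\mapsto\pm y_i^{\pm1}$.

\begin{fact}[{\cite{Lau84}}]\label{laurent}
The torsion points of a proper subvariety of $\Gm^m$ over $\CC$ lie in finitely many proper algebraic subgroups.
\end{fact}

\subsubsection*{Setting.}
Let $\cU$ be an ultrafilter on $\N$ disjoint from $\mathcal I_{\varepsilon_0}$, and let $M=\prod_nM_n/\cU$. Let $\cR$ be the ultrapower of $\R_{\mathrm{an},\exp}$, so that $M=\cR(\sqrt{-1})$ as a field.

Call a finite tuple $b=(b_n)_n$ from $\cR$ \emph{small} if there are $0\le\varepsilon<\varepsilon_0$ and sets $B_j$ with $\abs{B_j}=O(2^{\varepsilon j})$, such that for $\cU$-almost all $n$ we have $b_n\in B_j$, where $2^j\le n<2^{j+1}$. If $b$ is small, then so is every tuple from $\dcl(b)$. By the choice of $\cU$, the element $\nu$ is not small.

\begin{lemma}\label{small base}
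Let $y$ be a tuple from $\Z^\cU$, bounded by $\nu^h$ for some $h\in\N$. There is a small $b$ such that any transcendence basis $y'\subseteq y$ over $\dcl(b)$ is $\dcl$-independent over $b$.
\end{lemma}

\begin{proof}
Choose a small $b$ that minimizes $\td(y/\dcl(b))$, and let $\varepsilon$, $B_j$ witness that it is small. If $y'$ is $\dcl$-dependent over $b$, then $y'\in Z_b$ for a definable family of sets of dimension less than $\abs{y'}$. Choose $\varepsilon'>0$ with $\varepsilon+h\varepsilon'<\varepsilon_0$. For each $j$, apply Fact \ref{pw} with $\varepsilon'$ and $H=2^{h(j+1)}$ to every parameter in $B_j$. This gives $O(2^{(\varepsilon+h\varepsilon')j})$ hypersurfaces of bounded degree. Let $b'_n$ be the tuple of coefficients of one that was chosen for $b_n$ and contains $y'_n$. Then $bb'$ is small and $y'$ is algebraically dependent over $\dcl(bb')$, contradicting minimality.
\end{proof}

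\begin{theorem}\label{schanuel}
If $\cU$ is wide, then $M=\prod_nM_n/\cU$ has the Schanuel property.
\end{theorem}

\begin{proof}
Let $x\in(M^\times)^m$ be multiplicatively independent, with $x^{a_1}=\dots=x^{a_e}=1$, where the $a_l\in\Z[t]^m$ span a $\Q(t)$-space $L$ of dimension $e$. We show that $\td(x/\CC)\ge e$.

Let $z$ be the logarithm of $x$ with imaginary parts in $[0,2\pi)$. Then
\begin{equation}\label{periods}
a_l(\nu)\cdot z=2\pi\sqrt{-1}\,k_l\qquad(1\le l\le e),
\end{equation}
where the $k_l\in\Z^\cU$ are bounded by a power of $\nu$. Apply Lemma \ref{small base} to $y=(\nu,k_1,\dots,k_e)$ to get $b$ and $y'$. Put $\cR_0=\dcl(b)$ and $C=\cR_0(\sqrt{-1})\supseteq\CC$.

As in \cite{JW08}, extend $y'$ to a $\dcl$-basis of $\cR$ over $\cR_0$. Every element of $\cR$ is $f(u)$, with $u$ a tuple from the basis and $f$ definable over $\cR_0$. The germ of $f$ at $u$ is $C^1$ and is determined by $f(u)$. So the partial derivatives define derivations of $\cR$, with field of constants $\cR_0$. They extend to $M$ with field of constants $C$, and by the chain rule $\partial z_i=\partial x_i/x_i$ and $\partial y_i=\partial(\exp y_i)/\exp y_i$.

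Let $Y=\{q\in\Q^m:q\cdot z\in C\}$ and $e_0=\dim(L\cap Y)$. Then $x^Y\subseteq C$, so it is enough to prove
$$\td(x/C)\ge e-e_0\qquad\text{and}\qquad\td(x^Y/\CC)\ge e_0.$$

For the first inequality, choose a subtuple of $z$ that is a $\Q$-basis of $z$ modulo $C$. It has length $m-\dim Y$. Extend it by a subtuple $y''$ of $y'$ to a $\Q$-basis of $(z,y')$ modulo $C$. The Jacobian matrix of this basis has rank at least $\abs{y'}=\td(y/C)$. Applying Fact \ref{ax} and discarding $\exp y''$ gives $\td(z,y,x/C)\ge m-\dim Y+\td(y/C)$. Hence
$$\td(z/C(y))+\td(x/C)\ge m-\dim Y.$$
By \eqref{periods} and the definition of $Y$, the tuple $z$ satisfies $e+\dim Y-e_0$ independent affine equations over $C(y)$. So $\td(z/C(y))\le m-e-\dim Y+e_0$, and the inequality follows.

For the second inequality, note that $L\cap Y$ is spanned by vectors $a=\sum_{i\le r}t^iq_i$ with $q_i\in Y\cap\Z^m$ and $x^a=1$. For such an $a$ put $u_i=x^{q_i}\in C$. The real and imaginary parts of $u$ form a small tuple. If complex numbers $w_0,\dots,w_r$ satisfy $\prod_iw_i^{n^i}=1$ for $r+1$ different integers $n$, then they are all roots of unity, since a Vandermonde determinant is non-zero. So, as $\nu$ is not small, the $n$-th coordinate of every $u_i$ is a root of unity for $\cU$-almost all $n$.

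The vectors $q_i$ obtained in this way span a space of dimension at least $e_0$. Choose $e_0$ independent ones. The corresponding elements $x^q$ are multiplicatively independent, and are roots of unity in almost every coordinate. By Fact \ref{laurent} and \L o\'s's theorem, they are algebraically independent over $\CC$.
\end{proof}

\begin{remark}\label{zp}
The Zilber--Pink conjecture for tori \cite{Zil02} implies the following: if an irreducible $V\subseteq\Gm^m$ over $\CC$ lies in no proper algebraic subgroup, then the points of $V$ lying in algebraic subgroups of codimension greater than $\dim V$ are not Zariski dense in $V$. Taking for $V$ the locus of $x$ over $\CC$, we see that the conjecture gives the Schanuel property for every power field.
\end{remark}

\section{Existentially closed power fields}

Throughout this section, $M$ is a power field with the Schanuel property. We first solve the systems of equations of predimension $0$, and then use the solutions to extend isomorphisms.

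\subsection{Existence of solutions}

\begin{definition}
Let $m\ge2$, let $V\subseteq\Gm^m$ be an irreducible variety of dimension $d\ge1$, and let $L\subseteq\Q(t)^m$ be a subspace of dimension $d$. Call $(V,L)$ a \emph{minimal pair} if $\rho(Y)>\dim(L\cap Y)$ for every $\Q$-subspace $0\ne Y\subsetneq\Q^m$.
\end{definition}

Taking for $Y$ a line shows that a minimal pair has $L\cap\Q^m=0$ as sets, that is, $L$ contains no non-zero constant vector.

\begin{theorem}\label{existence}
Let $(V,L)$ be a minimal pair over $M$, and let $a_1,\dots,a_d\in\Z[t]^m$ be a basis of $L$. For every $b\in(M^\times)^d$, the set
$$\{x\in V(M): x^{a_1}=b_1,\ \dots,\ x^{a_d}=b_d\}$$
is Zariski dense in $V$.
\end{theorem}

\begin{proof}
By Lemma \ref{ax lemma}(2), the forms $\eta(a_l(\nu))$ are independent on $V$. So Proposition \ref{weights} applies to the $\Q[t]$-span $N$ of the $a_l$. It gives a filtration $(W_s)$ of $\Q^m$, a weighted degree $\abs{\cdot}$ on $\Q[t]^m$, and a reduced basis $a'_1,\dots,a'_d$ of $N$.

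We may assume that $a_l=a'_l$. Indeed, divide the $a'_l$ by an integer so that $a_i=\sum_lp_{il}a'_l$ with $p_{il}\in\Z[t]$, and take $r\ge1$ with $ra'_l\in\Z[t]^m$. The matrix $(p_{il}(\nu))$ is non-singular, so there is $b'$ with $b_i=\prod_l(b'_l)^{p_{il}}$. It is enough to solve $y^{ra'_l}=b'_l$ on a component of the preimage of $V$ under $y\mapsto y^r$. This change preserves $\rho$ and multiplies the forms by constants.

Put $\eta_l=\eta(a_l(\nu))$ and $\lambda_l=\abs{a_l}$, and order the basis so that $\lambda_1\le\dots\le\lambda_d$. Let $\varphi(x)=(x^{a_1},\dots,x^{a_d})$, and let $D\in\N^\cU$ be the degree of $\varphi$ on $V$. By Lemma \ref{degree} and Proposition \ref{weights}, we have $D>0$ and:
\begin{itemize}
\item[$(*)$] if $e\in\Z[t]^m$ and $\abs e<\lambda_j$, then the map obtained from $\varphi$ by replacing $a_j$ with $e$ has degree $O(D/\nu)$ on $V$.
\end{itemize}
Call an internal set \emph{negligible} if its size is at most $\varepsilon D$ for every real $\varepsilon>0$.

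Let $V_0\subseteq V$ be non-empty and open. We must find a solution in $V_0$. Shrink $V_0$ so that it is smooth and $\eta_1\wedge\dots\wedge\eta_d$ has no zero on it. Then $\varphi$ is \'etale on $V_0$, and its fibres there have at most $D$ points. Let $A$ be a countable closed subfield containing $\nu$ and $b$, over which $V$ and $V_0$ are defined. Take $\beta_l$ and $\partial_l$ as in Remark \ref{generic}, and let
$$X_j=V_0(M)\cap\varphi^{-1}(b_1,\dots,b_j,\beta_{j+1},\dots,\beta_d).$$
We prove by induction on $j$ that, for every non-empty open $V_1\subseteq V_0$ over $A$ and every real $\varepsilon>0$,
\begin{equation}\label{induction}
\abs{X_j\cap V_1}\ge(1-\varepsilon)D.
\end{equation}
The case $j=0$ holds because $\beta$ is internally generic, and the case $j=d$ proves the theorem.

Assume \eqref{induction} for $j-1$, and put $\lambda=\lambda_j$. Let $K\supseteq M$ be the ultrapower of the field of Puiseux series over $\CC$ in a variable $\tau$. It carries the map $\theta(y)=y^\nu$ and a valuation $v:K^\times\to\Q^\cU$ with $v(\tau)=1$. Extend $\partial_{j+1},\dots,\partial_d$ to $K$ coefficientwise, and put $\partial=\tau\,d/d\tau$. These derivations satisfy \eqref{log derivative}, vanish on $A$, and do not decrease $v$. Let
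$$X=V_0(K)\cap\varphi^{-1}\bigl(b_1,\dots,b_{j-1},\,b_j(1+\tau),\,\beta_{j+1},\dots,\beta_d\bigr).$$
In almost every coordinate $i$, this right-hand side has the same field type over $A_i$ as the one defining $X_{j-1}$. So \eqref{induction} holds for $X$, and $X\setminus V_1$ is negligible for every $V_1$ as above.

Given $V_1$, take a polynomial $f$ over $A$ with $\emptyset\ne V\cap\{f\ne0\}\subseteq V_1$. If $x\in X$ and $x_1,\dots,x_m,f(x)$ all have valuation $0$, then the residue of $x$ lies in $X_j\cap V_1$. Distinct such points have distinct residues, because $\varphi$ is \'etale on $V_0$. So it is enough to show, for every polynomial $g$ over $A$ that is non-zero on $V$, that the set $\{x\in X:v(g(x))\ne0\}$ is negligible. Assume towards a contradiction that it is not.

\begin{claim}\label{count}
Let $e\in\Z[t]^m$ with $\abs e<\lambda$, and let $c\in A^\times$. The set of $x\in X$ with $x^e\ne c$ and $v(x^e-c)\ge\nu^{-1/2}$ is negligible.
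\end{claim}

Work in a single coordinate. The equations with index $l\ne j$ cut out a smooth curve in $V_0$. The points of $X$ come from the places of this curve at which $x^{a_j}=b_j$. A place of ramification index $r$ gives $r$ points, and at each of them $v$ is the order of vanishing divided by $r$. So the sum of the positive finite values $v(x^e-c)$, for $x\in X$, is at most the degree of $x^e$ on those components of the curve where it is not constant. This degree counts isolated points of a fibre of the map in $(*)$, so it is at most the degree of that map. The set in the claim therefore has size $O(D\nu^{-1/2})$, which proves the claim.

Since $A$ is countable, saturation gives $x\in X$ that is generic in $V$ over $A$, satisfies $v(g(x))\ne0$, and lies in none of the sets of Claim \ref{count}. Fix this $x$. Coarsen $v$ by the convex subgroup of infinitesimals of $\Q^\cU$. Let $O$ be the resulting valuation ring. Its maximal ideal is
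$$\fm=\{y\in K: v(y)>\varepsilon\text{ for some real }\varepsilon>0\}.$$
Note that $1+\tau\in1+\fm$, and that $1+\fm$ is a $\Z[t]$-submodule of $K^\times$.

\begin{claim}\label{no low}
If $e\in\Z[t]^m\setminus L$ and $\abs e<\lambda$, then $x^e\notin A^\times(1+\fm)$.
\end{claim}

Otherwise $x^e\in A^\times$, by the choice of $x$. Then $\partial,\partial_{j+1},\dots,\partial_d$ annihilate the $j$ forms $\eta_1,\dots,\eta_{j-1},\eta(e(\nu))$. These $d-j+1$ derivations are independent on $A(x)$, as their pairing with $\eta_j,\dots,\eta_d$ is diagonal and non-singular. So the $j$ forms are dependent. Let $U$ be the span of $a_1,\dots,a_{j-1},e$, which has dimension $j$. Lemma \ref{ax lemma}(2) gives $Y$ with $\dim(U\cap Y)>\rho(Y)$. Clearly $Y\ne0$, and $Y\ne\Q^m$ since $j\le d$. But
$$\dim(L\cap Y)\ge\dim(U\cap Y)-1\ge\rho(Y),$$
which contradicts minimality and proves the claim.

Let $L_j$ be the $\Q(t)$-span of $a_1,\dots,a_j$. Let $Y_1\subseteq Y_0\subseteq\Q^m$ be the subspaces spanned by the $q\in\Z^m$ with $x^q\in A^\times(1+\fm)$ and with $x^q\in M^\times(1+\fm)$, respectively.

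\begin{claim}\label{no constant}
$L_j\cap Y_1=0$.
\end{claim}

Otherwise there is a non-zero $a=\sum_{l\le j}p_la_l$, with $p_l\in\Q[t]$, all of whose coefficients lie in $Y_1$. Let $t^rq$ be its term of highest degree in $t$. Since $\lambda_l\le\lambda$ for $l\le j$, all the coefficients of $a$ lie in $W_\lambda$. Hence $\abs a\le r+\lambda$ and $\abs{a-t^rq}<r+\lambda$. The basis is reduced, so $\deg p_l\le r+\lambda-\lambda_l$. Let $\gamma_l$ be the coefficient of $t^{r+\lambda-\lambda_l}$ in $p_l$, and put
$$a'=\sum_{l\le j}\gamma_lt^{\lambda-\lambda_l}a_l,\qquad e=q-a'.$$
Then $\abs{a-t^ra'}<r+\lambda$, so $\abs e<\lambda$. Also $e\notin L$, because $q\notin L$. After multiplying $a$ by a suitable integer, both $x^q$ and $x^{a'}$ lie in $A^\times(1+\fm)$, and so does $x^e$. This contradicts Claim \ref{no low}.

Now form $K^{\mathrm{gr}}\supseteq M$ and $\bar x$ with respect to the valuation ring $O$.

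\begin{claim}\label{independent}
The forms $\eta_1,\dots,\eta_j$, computed at $\bar x$, are independent in $\Omega_{K^{\mathrm{gr}}/A}$.
\end{claim}

By Lemma \ref{ax lemma}(2), it is enough to show that $\td(\bar x^Y/A)\ge\dim(L_j\cap Y)$ for every $Y\subseteq\Q^m$.

The derivation $\partial$ induces a derivation of $K^{\mathrm{gr}}$ with $\partial\bar y/\bar y=\res(\partial y/y)$. Let $C\supseteq M$ be its field of constants. We have $\bar y\in C$ if and only if $y\in M^\times(1+\fm)$. Indeed, the constant term of the series $\partial y/y$ is $v(y)$, and if $y=y_0(1+u)$ with $y_0\in M^\times$ and $v(u)>0$, then $v(\partial y/y)=v(u)$. For $l\le j$, the element $\partial(x^{a_l})/x^{a_l}$ is $0$ or $\tau/(1+\tau)$, so the induced derivation annihilates our forms. Lemma \ref{ax lemma}(1), applied to $L_j\cap Y$, gives
$$\td(\bar x^Y/C)\ge\dim(L_j\cap Y)-\dim(L_j\cap Y\cap Y_0).$$

The elements of $\bar x^{Y\cap Y_0}$ lie in $M$, and modulo $A^\times$ they span a copy of $(Y\cap Y_0)/(Y\cap Y_1)$. Any vector in $L_j\cap Y\cap Y_0$ has a non-zero multiple $a=\sum_it^iq_i$ such that $x^a\in A^\times(1+\fm)$ and $x^{q_i}\in M^\times(1+\fm)$ for all $i$. Then $\prod_i\theta^i(\bar x^{q_i})\in A^\times$, which is a relation over $A$ inside $M$. By Claim \ref{no constant}, independent vectors remain independent modulo $Y_1$. As $A$ is closed, \eqref{delta} gives
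$$\td(\bar x^{Y\cap Y_0}/A)\ge\dim(L_j\cap Y\cap Y_0).$$
Adding the two inequalities proves the claim.

To finish, write $g$ for $g(x)$, and write
$$\frac{dg}{g}=\sum_{l=1}^d\gamma_l\eta_l\qquad(\gamma_l\in A(x)).$$
For $l>j$ we have $\gamma_l=\partial_lg/g\in O$. Suppose that some $\gamma_l$ is not in $O$, and divide the relation by a coefficient of least valuation. The coefficients of $dg/g$ and of $\eta_{j+1},\dots,\eta_d$ then lie in $\fm$. So Lemma \ref{reduction} gives a non-trivial relation among $\eta_1,\dots,\eta_j$ at $\bar x$, contrary to Claim \ref{independent}. Hence $\gamma_j\in O$, and
$$\frac{\partial g}{g}=\gamma_j\,\frac{\tau}{1+\tau}\in\fm.$$
The constant term of this series is $v(g)$, so $v(g)=0$. This contradicts the choice of $x$.
\end{proof}

\subsection{Extending isomorphisms}

\begin{proposition}\label{extension}
Let $F$ be a $\theta$-field, and let $f:A\to A'$ be an $L_\theta$-isomorphism between countable closed subfields of $F$ and of $M$. For every $c\in F$, the map $f$ extends to an isomorphism between countable closed subfields whose domain contains $c$.
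\end{proposition}

\begin{proof}
Assume $c\notin A$. By Lemma \ref{closure}, it is always enough to extend $f$ to an isomorphism between strong subspaces of finite dimension over $A^\times$ and $A'^\times$.

Suppose first that $\delta(X/A)\ge1$ for every finite $X\ni c$. Then $c$ is transcendental and generates a free module over $A^\times$, and the subspace generated by $A^\times$ and $c$ is strong. So it is enough to find $c'\in M$ with the same property over $A'$. Let $c'$ be internally generic over $A'$, with derivation $\partial$ and field of constants $C$. Given a finite $X\ni c'$, take a basis $x$ of the subspace it generates over $A'^\times$. Let $L$ be the span of its relations, and let $Y$ be spanned by the $q$ with $x^q\in C$. By \eqref{log derivative}, $\partial$ annihilates the forms given by $L$, and it does not vanish on $C(x)$. So Lemma \ref{ax lemma}(1) gives $\td(x/C)\ge1+\dim L-\dim(L\cap Y)$. By \eqref{delta},
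$$\delta(X/A')\ge1+\delta(x^Y/A')\ge1.$$

In the remaining case, $c$ lies in a subspace $B\supseteq A^\times$ with $\delta(B/A)=0$. We extend $f$ to a closed subfield containing $B$, by induction on $m=\dim(B/A^\times)$. Let $x$ be a basis of $B$ over $A^\times$, with a coherent system of roots, and let $N$ be its module of relations.

Let $m=1$. Then $x$ is transcendental over $A$, so $N$ is generated by a polynomial $p$ of positive degree. We need $x'\in M$, with a system of roots, such that $x'^a=f(x^a)$ for $a\in N$, and $x'^a\notin A'$ for all non-zero $a$ of degree less than $\deg p$. For sufficiently divisible $r$, finitely many of these conditions follow from a system
$$y^{P(\nu)}=b,\qquad y^{Q_i(\nu)}\ne c_i\quad(i\le s)$$
in $y=x'^{1/r}$, where $P,Q_i\in\Z[t]$ are non-zero and $\deg Q_i<\deg P$. It has a solution because $\abs{P(\nu)}>\sum_i\abs{Q_i(\nu)}$. So $x'$ exists by saturation. It is transcendental over $A'$ and has $\delta(x'/A')=0$, as required.

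Let $m\ge2$, and let $L$ be the $\Q(t)$-span of $N$. The module $L\cap\Q[t]^m$ is finitely generated, and each of its generators $e$ has $\delta(x^e/A)=0$. Using the case $m=1$, extend $f$ so that $A$ contains these elements $x^e$. By Remark \ref{basic}, we still have $\delta(B/A)=0$. If the dimension of $B$ over $A^\times$ has dropped, we conclude by induction. Otherwise neither the transcendence degree nor the rank has dropped, so $L$ is unchanged, and now $N=L\cap\Q[t]^m$. If $\delta(x^Y/A)=0$ for some $0\ne Y\subsetneq\Q^m$, we apply the induction hypothesis twice.

So by \eqref{delta} we may assume that $(V_r,L)$ is a minimal pair for every $r$, where $V_r$ is the locus of $x^{1/r}$ over $A$. We look for $x'$ in $M$, with a system of roots, such that each $x'^{1/r}$ is generic in $f(V_r)$ over $A'$, and $x'^a=f(x^a)$ for all $a\in N$. Finitely many elements of $N$ lie in the $\Z[t]$-span of some $\Q[t]$-basis $a_1,\dots,a_d$ of $N$. For sufficiently divisible $r$, finitely many of the conditions are therefore met by any $y$ in a suitable open subset of $f(V_r)$ with $y^{ra_l}=f(x^{a_l})$ for all $l$. Such a $y$ exists by Theorem \ref{existence}, so $x'$ exists by saturation.

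The module of relations $N'$ of $x'$ over $A'$ contains $N$. As $A'$ is closed, $N'$ has rank at most $d$, so $N'\subseteq L\cap\Q[t]^m=N$. Hence $x\mapsto x'$ defines an isomorphism of subspaces. Both are strong, since $\delta=0$ on both sides.
\end{proof}

\begin{theorem}\label{ec}
A power field $M$ with the Schanuel property is existentially closed in every $\theta$-field $F\supseteq M$ in which $M^\times$ is strong.
\end{theorem}

\begin{proof}
The parameters of an existential formula lie in a countable closed subfield $A$ of $M$, which is closed in $F$ by transitivity. By Proposition \ref{extension}, the identity of $A$ extends to an embedding into $M$ whose domain contains any given finite tuple of witnesses.
\end{proof}

\section{Classification}

\subsection{The limit theory}

We now describe the types and the complete theories of power fields, and deduce the limit law.

\begin{theorem}\label{elementary}
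Let $M,M'$ be power fields with the Schanuel property, with exponents $\nu,\nu'$.
\begin{enumerate}
\item Every $L_\theta$-isomorphism between closed subfields of $M$ and $M'$ is elementary.
\item $M\equiv M'$ if and only if $\nu$ and $\nu'$ have the same residue modulo every positive integer.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition \ref{extension}, the isomorphisms between countable closed subfields form a back-and-forth system. Now let $f:A\to A'$ be arbitrary. The $\theta$-field $A$ has the Schanuel property, so any finite subset of $A$ lies in a countable subfield $A_0$ that is closed in $A$. By transitivity, $A_0$ and $f(A_0)$ are closed in $M$ and $M'$.

(2) The residues of $\nu$ determine the action of $\theta$ on $\mu$, and conversely. If they agree with those of $\nu'$, then the identity of $\mu$ is an isomorphism of strong subspaces. Apply Lemma \ref{closure} and (1).
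\end{proof}

\begin{theorem}\label{limit law}
Let $\sigma$ be a sentence in the language of rings with a unary function symbol and with parameters from $\CC$. There is a periodic set $P\subseteq\N$ such that
$$\{n:M_n\vDash\sigma\}\mathbin{\triangle}P$$
is sparse. In particular, the set of $n$ with $M_n\vDash\sigma$ has a natural density, which is rational.

Furthermore, this symmetric difference is finite for every $L_\theta$-sentence if and only if every power field has the Schanuel property. This is the case if the Zilber--Pink conjecture holds for tori.
\end{theorem}

\begin{proof}
Choose $k$ to contain the parameters, and let $S=\{n:M_n\vDash\sigma\}$. For $0<\varepsilon\le1/2$, let $\mathcal W_\varepsilon$ be the compact space of ultrafilters on $\N$ that are disjoint from $\mathcal I_\varepsilon$. Taking limits gives a continuous map $\mathcal W_\varepsilon\to\widehat\Z$. It is onto, since no arithmetic progression lies in $\mathcal I_\varepsilon$.

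By Theorems \ref{schanuel} and \ref{elementary}, whether $S\in\cU$ depends only on the image of $\cU\in\mathcal W_\varepsilon$. So the ultrafilters that contain $S$, and those that do not, map onto complementary closed subsets of $\widehat\Z$. These sets are clopen, and they do not depend on $\varepsilon$ because $\mathcal W_{1/2}\subseteq\mathcal W_\varepsilon$. Let $P$ be the trace of the first one on $\N$. Then $S\mathbin\triangle P$ belongs to no member of $\mathcal W_\varepsilon$, so it lies in $\mathcal I_\varepsilon$.

If every power field has the Schanuel property, the same argument applies to the ideal of finite sets. Conversely, suppose that all the differences are finite. Then the theory of any power field depends only on the residues of $\nu$, and so it is the theory of an ultraproduct along a wide ultrafilter. Remark \ref{S elementary} gives the Schanuel property. The last assertion is Remark \ref{zp}.
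\end{proof}

\begin{question}
Can $P$ be computed from $\sigma$, when $\sigma$ has no parameters?
\end{question}

\subsection{Superstability}

The ultraproducts in \cite{dEKN} have TP$_2$. The limits of the power maps are much tamer.

\begin{theorem}\label{superstable}
The theory of a power field with the Schanuel property is superstable. In particular, $\prod_nM_n/\cU$ is superstable for every wide ultrafilter $\cU$.
\end{theorem}

\begin{proof}
Every model of the theory embeds elementarily in an ultrapower $M$ of the given field. This $M$ is a power field, and it has the Schanuel property by Remark \ref{S elementary}. So it is enough to show that $M$ realizes at most $\kappa$ many $1$-types over a closed subfield $A$ of size $\kappa\ge2^{\aleph_0}$.

Let $c\in M\setminus A$. Choose a strong subspace $B\ni c$ of finite dimension over $A^\times$, a basis $x$ of $B$ over $A^\times$ with $x_1=c$, and a coherent system of roots. Consider the following data: the loci $V_r$ of the tuples $x^{1/r}$ over $A$, the module of relations $N$, and the map $\chi:N\to A^\times$ given by $\chi(a)=x^a$. They determine $(B,x)$ up to an isomorphism of subspaces over $A$. By Lemma \ref{closure} and Theorem \ref{elementary}, they determine the type of $c$ over $A$.

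There are $\kappa$ possibilities for $V_1$, for $N$, and for the values of $\chi$ on a $\Q[t]$-basis $a_1,\dots,a_d$ of $N$. Once these are fixed, there are finitely many possibilities for each $V_r$, which is a component of the preimage of $V_1$, and for each $\chi(a_l/r)$, which is an $r$-th root of $\chi(a_l)$. So there are at most $\kappa\cdot2^{\aleph_0}=\kappa$ types.
\end{proof}

\appendix
\section{Degrees of monomial maps}

This appendix supplies the estimate $(*)$ in the proof of Theorem \ref{existence}. It does not use the Schanuel property.

Let $M$ be a power field, and let $V\subseteq\Gm^m$ be an irreducible variety of dimension $d\ge1$. Let $E\subseteq M$ be a countable algebraically closed field of definition of $V$, and let $x$ be a generic point over $E$. For $e_1,\dots,e_d\in\Q[t]^m$, put
$$\omega(e_1,\dots,e_d)=\eta(e_1)\wedge\dots\wedge\eta(e_d).$$
This is a polynomial in $t$ whose coefficients are $d$-forms on $V$. If the $e_l$ lie in $\Z[t]^m$, let $D(e_1,\dots,e_d)\in\N^\cU$ be the degree of the map $(x^{e_1},\dots,x^{e_d})$ on $V$, computed in each coordinate. The degree of a map that is not dominant is $0$.

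\subsection{Degrees and forms}

\begin{lemma}\label{degree}
If $\omega(e_1,\dots,e_d)=0$, then $D(e_1,\dots,e_d)=0$. If it has degree $s$ in $t$, then $D(e_1,\dots,e_d)/\nu^s$ lies between two positive real numbers.
\end{lemma}

\begin{proof}
Take a smooth projective model of $V$ over $E$, with a simple normal crossings divisor containing the zeros and poles of the $x_i$. Call a point $P$ a \emph{corner} if it lies on $d$ components of this divisor. Let $R_P$ be the $m\times d$ matrix of the orders of the $x_i$ along these components. In almost every coordinate we obtain such a model over $\CC$, with the same matrices.

First, over $\CC$, the monomial map $y=x^B$ given by a $d\times m$ integer matrix $B$ satisfies
\begin{equation}\label{corners}
\max_P\abs{\det BR_P}\le\deg(x^B)\le\sum_P\abs{\det BR_P}.
\end{equation}
If the map is not dominant, then $\bigwedge_l dy_l/y_l=0$, so its residues $\pm\det BR_P$ vanish. Otherwise, take a monomial valuation of $\CC(y)$ with $\Q$-independent real weights. Its residue field is $\CC$, so the degree is the sum of the ramification indices of its extensions to $\CC(V)$. At the centre of an extension, the $x_i$ are units times monomials in the local equations of the divisor. Their values have rational rank $d$, so the centre is a corner $P$, and the extension is a monomial valuation at $P$. It is determined by $P$, and its ramification index is $\abs{\det BR_P}$. Every corner with non-zero determinant occurs for a suitable choice of weights. This proves \eqref{corners}.

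Second, let $\xi\in\bigwedge^d\Q^m$. We claim that the logarithmic $d$-form $\eta(\xi)$ vanishes if all its residues at the corners vanish. Embed $E$ in $\CC$, and use the mixed Hodge structure on $H^d$ of the complement of the divisor \cite[\S3.2]{Del71}. The class of $\eta(\xi)$ lies in $F^d$. It is rational up to the factor $(2\pi\sqrt{-1})^d$, so it lies in $\overline{F}{}^d$ too. If the residues vanish, the class has weight less than $2d$, and hence is zero. Logarithmic forms inject into cohomology, so $\eta(\xi)=0$.

Now let $B(t)$ have rows $e_1,\dots,e_d$. Applying the claim to each coefficient of $e_1\wedge\dots\wedge e_d$ shows that
$$\deg\omega(e_1,\dots,e_d)=\max_P\deg\det(B(t)R_P).$$
The lemma follows from \eqref{corners} with $B=B(\nu)$.
\end{proof}

\subsection{Weights}

By a \emph{filtration} we mean an increasing family $(W_s)_{s\in\Z}$ of subspaces of $\Q^m$, equal to $0$ for $s\ll0$ and to $\Q^m$ for $s\gg0$. Choose a basis $q_1,\dots,q_m$ and weights $w_i\in\Z$ such that $W_s$ is spanned by the $q_i$ with $w_i\le s$.

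For non-zero $a=\sum_if_iq_i\in\Q[t,t^{-1}]^m$, let $\abs a=\max_i(\deg f_i+w_i)$. The \emph{leading vector} of $a$ is $\sum_ic_iq_i$, where $c_i$ is the coefficient of $t^{\abs a-w_i}$ in $f_i$. We define $\abs{\cdot}$ in the same way on $d$-fold exterior products, giving $q_I=\bigwedge_{i\in I}q_i$ the weight $\sum_{i\in I}w_i$.

A basis $a_1,\dots,a_d$ of a submodule $N\subseteq\Q[t]^m$ is \emph{reduced} if its leading vectors are independent. In that case
$$\Bigl\lvert\sum_lp_la_l\Bigr\rvert=\max_l(\deg p_l+\abs{a_l})\qquad\text{and}\qquad\abs{a_1\wedge\dots\wedge a_d}=\sum_l\abs{a_l}.$$
A basis that minimizes $\sum_l\abs{a_l}$ is reduced, since a relation among the leading vectors would let us lower the largest $\abs{a_l}$ that occurs in it. Finally, put
$$h(W)=\sum_ss\bigl(\rho(W_s)-\rho(W_{s-1})\bigr).$$

The descent in the next proof is the one used by Murota \cite{Mur95} and Hirai \cite{Hir19} to compute degrees of determinants. Lemma \ref{ax lemma} allows us to carry it out with subspaces defined over $\Q$.

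\begin{proposition}\label{weights}
For every filtration $W$ and all $e_1,\dots,e_d\in\Q[t]^m$,
$$\deg\omega(e_1,\dots,e_d)\le\abs{e_1\wedge\dots\wedge e_d}-h(W)\le\sum_l\abs{e_l}-h(W).$$
Let $N\subseteq\Q[t]^m$ have rank $d$, and suppose that $\omega$ is non-zero on its bases. Then there is a filtration for which both inequalities are equalities on every reduced basis of $N$.
\end{proposition}

\begin{proof}
If $\eta(q_I)\ne0$, then for every $s$ at most $\rho(W_s)$ indices in $I$ have weight at most $s$. So $q_I$ has weight at least $h(W)$, with equality only if exactly $\rho(W_s)$ indices do for every $s$. This gives the first inequality, and the second is clear.

Choose $W$ to minimize $\Phi(W)=\abs{a_1\wedge\dots\wedge a_d}-h(W)$. This integer does not depend on the basis of $N$, and it is non-negative by the first part. Take the basis reduced, and let $U\subseteq\Q^m$ be the span of its leading vectors.

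Write $\Q^m=\bigoplus_sG_s$, where $G_s$ is spanned by the $q_i$ of weight $s$, and write $u_s$ for the components of a vector $u$. Put $F=E(x)$ and $E_s=E(x^{W_s})$. For $u\in F^m$, let $\bar\eta_s(u)$ be the class of $\eta(u_s)$ in
$$F\eta(W_s)/F\eta(W_{s-1})\subseteq\Omega_{F/E_{s-1}}.$$
By the first paragraph, the coefficient of $t^{\Phi(W)}$ in $\omega(a_1,\dots,a_d)$ is the determinant of $\bigoplus_s\bar\eta_s$ on $U\otimes F$. Assume towards a contradiction that it is zero.

For a subspace $U'\subseteq\Q^m$, let $n_s(U')$ be the dimension of the common kernel on $U'\otimes F$ of the maps $\bar\eta_r$ with $r\le s$. For $Y_r\subseteq G_r$, put $\rho_r(Y_r)=\rho(W_{r-1}+Y_r)-\rho(W_{r-1})$. We claim that there are $\Q$-subspaces $Y_r\subseteq G_r$ with
$$n_s(U')\le\dim\{u\in U':u_r\in Y_r\text{ for all }r\le s\}-\sum_{r\le s}\rho_r(Y_r).$$
This is trivial for $s\ll0$, and we proceed by induction. The common kernel of the $\bar\eta_r$ with $r<s$ is defined over $E_{s-1}$. Apply Lemma \ref{ax lemma}(2), over the field $E_{s-1}$, to its projection to $G_s\otimes E_{s-1}$. We obtain $Y_s\subseteq G_s$ with
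$$n_s(U')\le n_{s-1}\bigl(\{u\in U':u_s\in Y_s\}\bigr)-\rho_s(Y_s),$$
and the induction hypothesis finishes the proof of the claim.

Taking $U'=U$ and $s\gg0$, we get $Y=\bigoplus_rY_r$ with $\dim(U\cap Y)>\sum_r\rho_r(Y_r)$. Change the basis within each $G_r$ so that $Y$ is spanned by some of the $q_i$, and lower the weights of these by $1$. The new filtration is $W'_s=W_s+Y_{s+1}$, and summation by parts gives
$$h(W')=h(W)-\sum_r\rho_r(Y_r).$$

On the other hand, the $\Q$-span of the vectors $t^{-\abs{a_l}}a_l$ has a basis in which $\dim(U\cap Y)$ members have their leading vector in $Y$. For the new weights, these members have degree at most $-1$, and the others have degree at most $0$. So $\abs{a_1\wedge\dots\wedge a_d}$ drops by at least $\dim(U\cap Y)$. Hence $\Phi(W')<\Phi(W)$, a contradiction.
\end{proof}

\end{document}
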